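# Self-joinings of von Neumann flows over arbitrary irrational rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A von Neumann flow is a special flow over an irrational rotation, under a piecewise absolutely continuous function with nonzero sum of jumps. These flows are known to be simple when the rotation number has bounded partial quotients. We prove that, for every rotation number, they have finitely many ergodic self-joinings up to time shifts, all finite-to-one except the product measure. If one jump is not a rational combination of the others, and in particular if there is only one jump, the flow has minimal self-joinings. For arbitrary jumps and a piecewise $C^2$ roof, it is simple for almost every rotation number, but not for all of them. It follows that every von Neumann flow is mildly mixing.

An appendix contains the twisting criterion on which the proofs rest. It applies to any weakly mixing special flow over a rotation under a function of bounded variation.

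## 1. Von Neumann flows

### 1.1. Introduction

Special flows over a rotation under a piecewise smooth function with nonzero sum of jumps were introduced by von Neumann [13], who proved that they are weakly mixing. This extends to piecewise absolutely continuous roofs [7], and such flows are never mixing [11]. When the rotation number $\alpha$ has bounded partial quotients, Frączek and Lemańczyk established a version of Ratner's property [14] and deduced mild mixing [5]. Under the same assumption, they later proved that these flows are simple, and that many of them have minimal self-joinings [6].

Less is known for other rotation numbers. For roofs with one jump, Kanigowski and Solomko showed that the absolute value of the jump is an isomorphism invariant [10]. Still for one jump, Dong and Kanigowski proved disjointness when these absolute values differ, and showed that for almost every $\alpha$ two smooth time changes are cohomologous or disjoint [4]. The part of the centralizer which lifts rotations of the base is studied in [3]. To our knowledge, outside the setting of [4], the description of self-joinings has remained open when the partial quotients are unbounded.

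This is the problem considered here. Theorem 2.1 shows, with no assumption on $\alpha$, that there are finitely many ergodic self-joinings up to time shifts. Theorem 3.1 gives minimal self-joinings for every $\alpha$ and generic jump sizes, including a single jump. Theorem 3.2 extends the simplicity theorem of [6] to almost every $\alpha$, and Theorem 3.3 shows that it cannot be extended to all $\alpha$. Consequences for factors are drawn in Section 4.

The method is adapted from the study by Janvresse, Roy and de la Rue of the infinite Chacon transformation [8], which builds on the classical argument of [9]. They follow a typical point of an ergodic measure and compare two consecutive crossings of a tower. If the coordinates meet different numbers of spacers at infinitely many scales, the measure is quasi-invariant under a map which moves only some coordinates, and it splits as a product. Otherwise it is a diagonal measure, which need not be a graph. Here a crossing is a piece of orbit of the rotation of length $q_n$, a denominator of $\alpha$, and Birkhoff sums of the roof replace the spacers.

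Consecutive crossings are not enough for us. With one jump, they only show that the difference $d$ between the two base points satisfies $\|q_nd\|\to0$. When the partial quotients are unbounded this has uncountably many solutions, which correspond to the weird diagonal measures of [8]. We eliminate them by comparing two crossings which are about $1/\|q_nd\|$ periods apart.

### 1.2. Construction of the flows

Let $\mathbb T=\mathbb R/\mathbb Z$. We write $\{y\}$ for the fractional part of $y$, $\langle y\rangle$ for its representative in $[-1/2,1/2)$, and $\|y\|=|\langle y\rangle|$.

Fix an irrational $\alpha$, with partial quotients $a_n$ and convergents $p_n/q_n$, and set $\theta_n=q_n\alpha-p_n$. The sequences $p_n,q_n,\theta_n$ satisfy $u_{n+1}=a_{n+1}u_n+u_{n-1}$, and $p_nq_{n-1}-p_{n-1}q_n=\pm1$. Moreover $1/(2q_{n+1})<|\theta_n|<1/q_{n+1}$, and $\|k\alpha\|\ge|\theta_n|$ for $0<k<q_{n+1}$.

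For $\varphi:\mathbb T\to\mathbb R$, let $\varphi^{(k)}(y)=\sum_{0\le j<k}\varphi(y+j\alpha)$, extended to $k<0$ by the cocycle relation. Then
$$\varphi^{(k)}(y+j\alpha)-\varphi^{(k)}(y)=\varphi^{(j)}(y+k\alpha)-\varphi^{(j)}(y).\tag{1}$$
If $\varphi$ has bounded variation, then $\varphi^{(k)}/k\to\int\varphi$ uniformly, and the Denjoy–Koksma inequality gives $|\varphi^{(q_n)}-q_n\int\varphi|\le\operatorname{Var}\varphi$.

The roof function is
$$f=g+\sum_{i=1}^m c_i\rho_i,\qquad \rho_i(y)=\{y-\beta_i\},$$
where $g$ is absolutely continuous on $\mathbb T$, $\inf f>0$, and $S:=\sum_ic_i\ne0$. The $c_i$ are the *jumps*.

We can write $g=g_1+g_2$, with $g_1$ a trigonometric polynomial and $\operatorname{Var}g_2$ arbitrarily small. Since $g_1$ is a constant plus a smooth coboundary, the oscillation of $g^{(q_n)}$ tends to $0$.

Let $X$ be the quotient of $\mathbb T\times\mathbb R$ by $(x,s+f(x))\sim(x+\alpha,s)$. We identify it with $\{(x,s):0\le s<f(x)\}$, with normalized Lebesgue measure $\mu$. The *von Neumann flow* is $T_t(x,s)=(x,s+t)$. We call $x$ the *base point* of $z=(x,s)$. By weak mixing [13, 7], $T_p$ is ergodic for each $p\neq0$.

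A *self-joining* is a probability measure $\lambda$ on $X^2$ with marginals $\mu$, invariant under all $T_t\times T_t$. Its *shifts* are the self-joinings $(\mathrm{Id}\times T_p)_*\lambda$. The flow is *simple* if every ergodic self-joining other than $\mu\otimes\mu$ is carried by the graph of an automorphism. It has *minimal self-joinings* if moreover all these automorphisms are of the form $T_p$.

## 2. Ergodic self-joinings of von Neumann flows

### 2.1. A finiteness theorem

Consider the finite symmetric sets
$$\Sigma:=\Big\{\sum_i c_iN_i:\ N_i\in\mathbb Z,\ |N_i|\le4\Big\},\qquad \Delta:=\{\sigma/S \bmod 1:\ \sigma\in\Sigma\}\subset\mathbb T,$$
and put $R:=|\Delta|^2\le81^m$.

**Theorem 2.1.** *Let $\alpha$ be any irrational number. Up to shifts, the flow has at most $R$ ergodic self-joinings other than $\mu\otimes\mu$. For each of them, the conditional measures given either coordinate are carried by at most $R$ points.*

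For $x,x'\in\mathbb T$, we set $d:=x'-x$, $\delta_n:=\langle q_nd\rangle$, and
$$D_k(\ell):=f^{(k)}(x'+\ell\alpha)-f^{(k)}(x+\ell\alpha),\qquad J_n:=1+\max_{0\le\ell\le q_{n+1}}|f^{(\ell)}(x')-f^{(\ell)}(x)|.$$
Note that $J_n=o(q_{n+1})$. When $\|k\alpha\|$ is small, both coordinates almost come back after $k$ steps, and $D_k(\ell)$ is the delay between their returns.

**Definition 2.2.** The pair $(x,x')$ is *untwisted* if the following holds. Whenever $n$ ranges over an infinite set and the integers $1\le k_n\le q_{n+1}$ satisfy $J_n\|k_n\alpha\|\to0$, we have for all $0<\varepsilon<M$
$$\#\{0\le\ell<q_{n+1}:\ \varepsilon\le|D_{k_n}(\ell)|\le M\}=o(q_{n+1}).$$

By Theorem A.1, for an ergodic self-joining other than $\mu\otimes\mu$, the base points almost surely form an untwisted pair.

### 2.2. Technical lemmas

**Lemma 2.3.** *Let $Q=q_{n+1}$, $y\in\mathbb T$, $|e|\le1/2$, and let $P\subset\mathbb Z$ be finite. Put $\omega=|P|(2|e|+1/Q)$, and let $A_j$ be the closed arc from $y+j\alpha$ to $y+j\alpha+e$.*

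*(a) For each $\beta\in\mathbb T$, the proportion of $\ell\in\{0,\dots,Q-1\}$ such that $\beta\in\bigcup_{r\in P}A_{\ell+r}$ is at most $\omega$.*

*(b) If $\varphi$ is right-continuous and of bounded variation, then*
$$\frac1Q\sum_{\ell=0}^{Q-1}\sum_{r\in P}\big|\varphi(y+(\ell+r)\alpha+e)-\varphi(y+(\ell+r)\alpha)\big|\le\omega\operatorname{Var}\varphi.$$

*Proof.* Any $Q$ consecutive points of an orbit are more than $1/(2Q)$ apart. Hence a given point lies in at most $2Q|e|+1$ out of $Q$ consecutive arcs $A_j$. This gives (a). Integrating the same bound against the total variation measure of $\varphi$ gives (b). ∎

Fix a countable family $\mathcal F$ of bounded Borel functions on $X$, dense in $L^2(\mu)$ and stable under composition with $T_r$ for rational $r$. By averaging along the flow, we may assume that $\sup|F\circ T_t-F|\to0$ as $t\to0$ for each $F\in\mathcal F$. A pair $(z,z')$ is *generic* for a self-joining $\lambda$ if
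$$\frac1L\int_0^LF(T_tz)\,G(T_tz')\,dt\longrightarrow\int F\otimes G\,d\lambda\qquad\text{for all }F,G\in\mathcal F.$$
A pair is generic for at most one self-joining. If $\lambda$ is ergodic, $\lambda$-almost every pair is generic for $\lambda$.

**Lemma 2.4.** *If $(z,z')$ is generic for $\lambda$, then $(z,T_pz')$ is generic for $(\mathrm{Id}\times T_p)_*\lambda$. If both pairs are generic for $\lambda\ne\mu\otimes\mu$, then $p=0$.*

*Proof.* The first assertion is clear for rational $p$, and follows in general by uniform approximation. In the second one, $\lambda$ is invariant under $\mathrm{Id}\times T_p$. If $p\ne0$, the ergodic theorem for $T_p$ gives $\int F\otimes G\,d\lambda=\int F\,d\mu\int G\,d\mu$, which is excluded. ∎

We now compare consecutive crossings. We have
$$\rho_i^{(q_n)}(x'+\ell\alpha)-\rho_i^{(q_n)}(x+\ell\alpha)=\delta_n+N_{n,i}(\ell),\tag{2}$$
where $N_{n,i}(\ell)$ is an integer, and $|N_{n,i}(\ell)|\le4$ by the Denjoy–Koksma inequality. Let $\sigma_n$ be an element of $\Sigma$ nearest to $-S\delta_n$, and put $\xi_n:=\delta_n+\sigma_n/S$.

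**Lemma 2.5.** *If $(x,x')$ is untwisted, then $\xi_n\to0$, hence $\operatorname{dist}(q_nd,\Delta)\to0$. Moreover, $\sum_ic_iN_{n,i}(\ell)=\sigma_n$ for all but $o(q_{n+1})$ integers $\ell\in[0,q_{n+1})$, and for all but $o(q_n)$ integers $\ell\in[0,q_n)$.*

*Proof.* By (2), uniformly in $\ell$,
$$D_{q_n}(\ell)=S\delta_n+\sum_ic_iN_{n,i}(\ell)+o(1).$$
In particular $D_{q_n}$ is bounded. Since $J_n=o(q_{n+1})$, both $k_n=q_n$ and $k_n=q_{n+1}$ are allowed in Definition 2.2. Thus the mean of $|D_{q_n}|$ tends to $0$ over $[0,q_{n+1})$, and also over $[0,q_n)$. All the assertions follow because $\Sigma$ is finite. ∎

We call an infinite set of integers $n$ *vanishing* for $d$ if $\delta_{n-1}\to0$ and $\delta_n\to0$ along it.

**Lemma 2.6.** *Let $d\in\mathbb T$.*

*(a) For each $n$ there exist $b\in\mathbb Z$ and $e\in\mathbb R$ with $d=b\alpha+e \bmod 1$ and $\delta_j=b\theta_j+q_je$ for $j=n-1,n$. They satisfy $|b|\le q_n(|\delta_{n-1}|+|\delta_n|)$.*

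*(b) Assume that $\operatorname{dist}(q_nd,\Gamma)\to0$ for some finite $\Gamma\subset\mathbb T$, that $d$ has a vanishing set, and that $a_{n+1}\delta_n\to0$ along every vanishing set. Then $d\in\mathbb Z\alpha$.*

*Proof.* (a) Lift $d$ to $\mathbb R$ and write $q_jd=m_j+\delta_j$. The system $bp_j+b'q_j=m_j$ ($j=n-1,n$) is unimodular, so it has an integer solution. Take $e=d-b\alpha-b'$. Then $\delta_j=b\theta_j+q_je$, and $q_{n-1}\delta_n-q_n\delta_{n-1}=\pm b$.

(b) Choose $\kappa>0$ such that every nonzero $\gamma\in\Gamma$ has $\|\gamma\|>2\kappa$. The set $\mathcal N=\{n:|\delta_{n-1}|<\kappa,\ |\delta_n|<\kappa\}$ is infinite, and it is vanishing by the choice of $\kappa$. So $a_{n+1}\delta_n+\delta_{n-1}\to0$ along $\mathcal N$. This number is congruent to $\delta_{n+1}$ modulo $1$. For large $n\in\mathcal N$ it is therefore equal to $\delta_{n+1}$, and $n+1\in\mathcal N$.

Hence $\delta_n\to0$, and $\delta_{n+1}=a_{n+1}\delta_n+\delta_{n-1}$ for all large $n$. Take $b,e$ as in (a) for one large $n$. The recurrence gives $\delta_j=b\theta_j+q_je$ for all $j\ge n$, which forces $e=0$. ∎

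The next lemma compares distant crossings.

**Lemma 2.7.** *If $(x,x')$ is untwisted, then $a_{n+1}\delta_n\to0$ along every vanishing set.*

*Proof.* Otherwise there is a vanishing set along which $a_{n+1}|\delta_n|\ge c$, for some $c\in(0,1)$. We work along this set and write $q,Q,\theta,\delta$ for $q_n,q_{n+1},\theta_n,\delta_n$. Note that $|\delta|Q\ge cq$.

Take $b,e$ from Lemma 2.6(a). Then $b=o(q)$, so $b\theta=o(q/Q)=o(\delta)$ and $qe\sim\delta$. Put
$$\varepsilon=\frac c{12m},\qquad h=\Big\lfloor\frac{\varepsilon}{|\delta|}\Big\rfloor,\qquad k=hq.$$
Then $k|e|\to\varepsilon$ and $k/Q\le\varepsilon/c$, and we have
$$\|k\alpha\|\le\frac{\varepsilon}{|\delta|Q}\le\frac\varepsilon{cq},\qquad k\Big(2|e|+\frac1Q\Big)\le\frac1{4m}+o(1).\tag{3}$$

We first check that $k$ is allowed in Definition 2.2. For $0\le\ell\le Q$, by (1),
$$f^{(\ell)}(x')-f^{(\ell)}(x)=\big[f^{(\ell)}(x+b\alpha+e)-f^{(\ell)}(x+b\alpha)\big]+\big[f^{(b)}(x+\ell\alpha)-f^{(b)}(x)\big].$$
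The first bracket is $O(Q|e|+1)$ by Lemma 2.3(b), and the second is $O(|b|)$. Thus $J_n=O(Q|\delta|/q)+o(q)$, and (3) gives $J_n\|k\alpha\|\to0$.

Now put $y_\ell=x+(\ell+b)\alpha$. Again by (1),
$$D_k(\ell)=\big[f^{(k)}(y_\ell+e)-f^{(k)}(y_\ell)\big]+\big[f^{(b)}(x+\ell\alpha+k\alpha)-f^{(b)}(x+\ell\alpha)\big].$$
We estimate the terms in mean absolute value over $0\le\ell<Q$. By Lemma 2.3(b), the second bracket has mean at most $|b|(2\|k\alpha\|+1/Q)\operatorname{Var}f$, which tends to $0$.

In the first bracket, write $g=g_1+g_2$ as in Section 1.2. The contribution of $g_1$ is $O(|e|)$. That of $g_2$ has mean at most $(1/(4m)+o(1))\operatorname{Var}g_2$, by Lemma 2.3(b) and (3). Since $\operatorname{Var}g_2$ is arbitrarily small, the contribution of $g$ tends to $0$ in mean.

Finally, $\sum_ic_i\rho_i$ contributes exactly $Ske$, unless one of the $k$ arcs from $y_\ell+r\alpha$ to $y_\ell+r\alpha+e$ ($0\le r<k$) contains some $\beta_i$. By Lemma 2.3(a) and (3), this exception concerns a proportion at most $1/4+o(1)$ of the integers $\ell$.

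Hence, for large $n$, at least half of the integers $\ell\in[0,Q)$ satisfy $|S|\varepsilon/2\le|D_k(\ell)|\le2|S|\varepsilon$. This contradicts Definition 2.2. ∎

Lemmas 2.5, 2.6(b) and 2.7 together give the following.

**Proposition 2.8.** *If $(x,x')$ is untwisted and $d=x'-x$ has a vanishing set, then $d\in\mathbb Z\alpha$.*

### 2.3. Proof of Theorem 2.1

**Lemma 2.9.** *Let the law of $(z_0,\dots,z_R)$ be a joining of $R+1$ copies of the flow, whose two-dimensional marginals are all singular with respect to $\mu\otimes\mu$. Then, almost surely, two of the $z_i$ lie on the same orbit.*

*Proof.* Almost every ergodic component of these marginals differs from $\mu\otimes\mu$. By Theorem A.1, the base points $x_0,\dots,x_R$ are almost surely pairwise untwisted.

For each $n$, label the index $i$ by points of $\Delta$ nearest to $q_{n-1}(x_i-x_0)$ and to $q_n(x_i-x_0)$. There are $R$ labels, so two indices $i\ne j$ have the same label for infinitely many $n$. By Lemma 2.5, these $n$ form a vanishing set for $x_j-x_i$. Proposition 2.8 gives $x_j-x_i\in\mathbb Z\alpha$. ∎

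Let $\lambda_0,\dots,\lambda_R$ be ergodic self-joinings other than $\mu\otimes\mu$, not necessarily distinct. Choose $z$ with law $\mu$. Given $z$, choose $z_0,\dots,z_R$ independently, so that $(z,z_i)$ has law $\lambda_i$.

By Theorem A.1 and Lemma 2.5, almost surely $\operatorname{dist}(q_n(x_j-x_i),\Delta-\Delta)\to0$. On the other hand, multiplication by $q_n$ preserves Lebesgue measure, so by Fatou's lemma the set of $d$ with $\operatorname{dist}(q_nd,\Delta-\Delta)\to0$ is negligible. The law of $(z_i,z_j)$ is therefore singular with respect to $\mu\otimes\mu$, and Lemma 2.9 applies.

Almost surely, then, $z_j=T_pz_i$ for some $i\ne j$ and some $p$, while each $(z,z_i)$ is generic for $\lambda_i$. By Lemma 2.4, $\lambda_j$ is a shift of $\lambda_i$. This proves the first assertion.

If all the $\lambda_i$ equal $\lambda$, Lemma 2.4 gives $p=0$. So two out of $R+1$ independent samples of the conditional measure of $\lambda$ given $z$ almost surely coincide. This measure is therefore carried by at most $R$ points. The other coordinate is treated in the same way. ∎

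## 3. Graph joinings and weird joinings

### 3.1. Minimal self-joinings

**Theorem 3.1.** *Assume that $c_1$ is not in the $\mathbb Q$-linear span of $c_2,\dots,c_m$, which is the case if $m=1$. Then the flow has minimal self-joinings, for every irrational $\alpha$.*

*Proof.* Let $(x,x')$ be untwisted, and let $H_n(\ell)$ be the left side of (2) for $i=1$. By assumption, the sum $\sum_ic_iN_i$ determines the integer $N_1$. So Lemma 2.5 provides a bounded sequence $\kappa_n\equiv\delta_n \pmod 1$ such that
$$H_n(\ell)=\kappa_n\quad\text{and}\quad H_{n+1}(\ell)=\kappa_{n+1}$$
for all but $o(q_{n+1})$ integers $\ell\in[0,q_{n+1})$. Exchanging the order of summation gives
$$\sum_{0\le \ell<q_{n+1}}H_n(\ell)=\sum_{0\le \ell<q_n}H_{n+1}(\ell).$$
Since $|H_n|\le4$, it follows that $\kappa_n=(q_n/q_{n+1})\kappa_{n+1}+o(1)$. As $q_n/q_{n+2}\le1/2$, we get $\limsup|\kappa_n|\le\frac12\limsup|\kappa_n|$. Hence $\delta_n\to0$, and $d\in\mathbb Z\alpha$ by Proposition 2.8.

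Thus, if $\lambda\neq\mu\otimes\mu$ is ergodic, $\lambda$-almost every pair has the form $(z,T_pz)$. For almost every $z$, the pair $(z,z)$ is generic for the diagonal joining. By Lemma 2.4, $\lambda$ is a shift of the diagonal joining. ∎

### 3.2. Simplicity

The first case of the next theorem is due to Frączek and Lemańczyk [6]. The arithmetic condition in the second case holds for almost every $\alpha$.

**Theorem 3.2.** *Assume either that $(a_n)$ is bounded, or that $a_{n+1}=o(q_n)$ and $f'$ has bounded variation. Then the flow is simple.*

*Proof.* We claim that $a_{n+1}\xi_n\to0$ for every untwisted pair. If $(a_n)$ is bounded, this is Lemma 2.5.

In the second case, suppose that $a_{n+1}|\xi_n|\ge c>0$ along an infinite set. Write $a,q,Q,\theta,\xi$ for $a_{n+1},q_n,q_{n+1},\theta_n,\xi_n$, and note that $a\to\infty$. Put $\varepsilon=c/(16m)$, $h=\lfloor\varepsilon/|\xi|\rfloor$ and $k=hq$. Then $h\le\varepsilon a/c$ and $\|k\alpha\|\le h|\theta|\le\varepsilon/(cq)$. Cutting the Birkhoff sums into blocks of length $q$ gives $J_n=O(a)+o(q)=o(q)$. So $k$ is allowed in Definition 2.2.

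We first estimate the contribution of $g$. By the Denjoy–Koksma inequality applied to $g'$, the function $g^{(q)}$ is Lipschitz with constant $\operatorname{Var}g'$. For $0\le j<q$, formula (1) gives, uniformly in $j$,
$$g^{(q)}(j\alpha)-g^{(q)}(0)=\int_0^\theta(g')^{(j)}=o(q|\theta|)=o(1/a).$$
These points $j\alpha$ are $2/q$-dense, so the oscillation of $g^{(q)}$ is $O(1/q)+o(1/a)=o(1/a)$. Thus $g$ contributes $o(h/a)=o(1)$ to $D_k(\ell)$.

Next let $\psi=\sum_ic_i\rho_i^{(q)}$. The contribution of $\sum_ic_i\rho_i$ to $f^{(k)}(y)$ is $\sum_{0\le r<h}\psi(y+r\theta)$. For these $r$ we have $\psi(y+r\theta)=\psi(y)+Sqr\theta$, unless one of the $q$ arcs from $y+j\alpha$ to $y+j\alpha+h\theta$ ($0\le j<q$) contains some $\beta_i$. By Lemma 2.3(a), this exception occurs at $y=x+\ell\alpha$ or $y=x'+\ell\alpha$ for a proportion of $\ell\in[0,Q)$ which is at most
$$2mq(2h|\theta|+1/Q)\le1/4+o(1).$$
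By Lemma 2.5, $\psi(x'+\ell\alpha)-\psi(x+\ell\alpha)=S\xi$ for all but $o(Q)$ of these $\ell$. Hence $D_k(\ell)=Sh\xi+o(1)$ for at least half of them. Since $h|\xi|\to\varepsilon$, this contradicts Definition 2.2, and the claim is proved.

The difference $d$ therefore belongs to
$$\mathcal D=\{d\in\mathbb T:\ a_{n+1}\operatorname{dist}(q_nd,\Delta)\to0\}.$$
Among $R+1$ elements of $\mathcal D$, the labelling used in Lemma 2.9 provides two whose difference $\tilde d$ has a vanishing set. Since $a_{n+1}\operatorname{dist}(q_n\tilde d,\Delta-\Delta)\to0$, Lemma 2.6(b) gives $\tilde d\in\mathbb Z\alpha$. So $\mathcal D$ meets at most $R$ cosets of $\mathbb Z\alpha$.

Let $\lambda\ne\mu\otimes\mu$ be ergodic. The coset of $x'-x$ is invariant under the diagonal flow, hence $\lambda$-almost surely constant. The conditional measures of $\lambda$ given either coordinate are then carried by one orbit, and by Lemma 2.4 by one point. Thus $\lambda$ is carried by the graph of an automorphism. ∎

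### 3.3. Construction of a weird joining

The assumption on $\alpha$ in the next theorem defines a dense $G_\delta$ set.

**Theorem 3.3.** *Assume that for every $r$ there is a reduced fraction $p/q$ with $q\equiv2 \pmod 4$ and $|q\alpha-p|<q^{-r}$. Then there exists $g\in C^\infty(\mathbb T)$ such that the von Neumann flow under $1+\{4x\}+g(x)$ is not simple.*

We use successive conjugations, in the spirit of Anosov and Katok [1]. The idea of obtaining an ergodic joining by repeatedly switching between two graphs appears in the work of Chaika and Eskin [2].

Let $f_0(x)=1+\{4x\}$. Let $\mathcal P$ be the set of pairs $(f,\Lambda)$, where $f-f_0$ is continuous, $\sup|f-f_0|\le1/2$, and $\Lambda$ is a self-joining of the flow under $f$. We view $\Lambda$ as a measure on $(\mathbb T\times[0,3])^2$, and use the uniform topology for $f$ and the weak topology for $\Lambda$.

For fixed $t$, the point $T_tz$ depends continuously on $(f,z)$, provided the orbit of the base point avoids $\frac14\mathbb Z$ and $T_tz$ has positive height. These conditions hold almost everywhere. Hence, if $(f_j,\Lambda_j)\in\mathcal P$ and $f_j\to f$ uniformly, every weak limit point of $(\Lambda_j)$ is a self-joining for $f$.

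For $K\ge1$ and $\gamma>0$, let $A_f(K,\gamma)$ be the set of pairs whose base points satisfy
$$\|K'\alpha-\tfrac12\|<\gamma\quad\text{and}\quad|f^{(K)}(x)-f^{(K')}(x')|<\gamma\qquad\text{for some }K'\in\mathbb Z.$$
This is an open condition on $(f,x,x')$ at points where $x,x'\notin\frac14\mathbb Z+\mathbb Z\alpha$. So $\Lambda(A_f(K,\gamma))$ is lower semicontinuous on $\mathcal P$.

We call $f$ *admissible* if $\sup|f-f_0|<1/2$ and
$$f(x)=f_0(x)-\tfrac12\big(W(x+\alpha)-W(x)\big),\qquad W\in C^\infty(\mathbb T),\quad W(x+\tfrac14)=-W(x).$$
Such an $f$ has period $1/2$, and
$$f(x+\tfrac14)-f(x)=W(x+\alpha)-W(x).\tag{4}$$
Consequently
$$v(x,s)=(x+\tfrac12,s)\quad\text{and}\quad\tau(x,s)=(x+\tfrac14,\ s-W(x))$$
define automorphisms which commute with the flow and with each other. Let $\Lambda_f$ be the average of the graph joinings of $\tau$ and $v\tau$.

**Lemma 3.4.** *Let $f$ be admissible, let $U$ be a neighbourhood of $(f,\Lambda_f)$ in $\mathcal P$, and let $r\ge1$, $\gamma>0$. There exist an admissible $\tilde f$ and $K\ge1$ such that*
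$$\|\tilde f-f\|_{C^r}<\gamma,\quad(\tilde f,\Lambda_{\tilde f})\in U,\quad\|K\alpha\|<\gamma,\quad\Lambda_{\tilde f}\big(A_{\tilde f}(K,\gamma)\big)>1-\gamma.$$

*Proof.* Fix a small $\eta>0$ and a smooth $\chi:\mathbb T\to[0,1]$, supported in $(0,1/4)$ and equal to $1$ on $[\eta,1/4-\eta]$. Let $q\to\infty$ along fractions as in the theorem, so that $\theta=q\alpha-p$ decays faster than any power of $q$. Put $k=q/2$. Then $k\alpha=1/2+\theta/2 \bmod 1$, and $q/4=1/2\bmod1$. Define
$$w_0(x)=\chi(qx)f^{(k)}(x),\qquad w(x)=w_0(x)-w_0(x+\tfrac14).$$
At a discontinuity $x$ of $f^{(k)}$, the point $qx$ is within $q|\theta|$ of $\frac12\mathbb Z$. So $w_0$ is smooth for large $q$. It has period $1/2$, hence $w(x+\frac14)=-w(x)$.

Let $\tilde f$ and $\tilde\tau$ correspond to $W+w$. We have
$$w_0(x+\alpha)-w_0(x)=\big(\chi(qx+\theta)-\chi(qx)\big)f^{(k)}(x+\alpha)+\chi(qx)\big(f(x+\theta/2)-f(x)\big).$$
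Therefore $\|\tilde f-f\|_{C^r}=O(|\theta|q^{r+1})\to0$, and $\tilde f^{(k)}-f^{(k)}\to0$ uniformly.

We write $\approx$ for equality in $\mathbb T\times\mathbb R$ up to $o(1)$, outside a set of points $z=(x,s)$ of measure $O(\eta)+o(1)$. Put $\iota(x)=1$ if $\{2qx\}<1/2$, and $\iota(x)=0$ otherwise. We claim that
$$\tilde\tau z\approx v^{\iota(x)}\tau z.\tag{5}$$
Recall that $\tilde\tau z=(x+\frac14,\ s-W(x)-w(x))$. Outside a set of measure $O(\eta)$, one of three cases occurs.

- We have $\iota(x)=0$. Then $w(x)=0$, and (5) is clear.
- We have $\chi(qx+\frac12)=1$. Then $w(x)=-f^{(k)}(x+\frac14)$, so $\tilde\tau z$ is equivalent to $(x+\frac14+k\alpha,\ s-W(x)+o(1))$.
- We have $\chi(qx)=1$. Then $w(x)=f^{(k)}(x)$. By (4), $f^{(k)}(x+\frac14)-f^{(k)}(x)=W(x+k\alpha)-W(x)=o(1)$. Also $f^{(k)}(x+\frac14-k\alpha)=f^{(k)}(x+\frac14)+O(k|\theta|)$, since $f$ has period $1/2$ and no discontinuity is crossed. So $\tilde\tau z$ is equivalent to $(x+\frac14-k\alpha,\ s-W(x)+o(1))$.

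Since $W$ is fixed and $k\alpha\to1/2$, this proves (5). In particular $(\tilde f,\Lambda_{\tilde f})\in U$ if $\eta$ is small and $q$ is large.

Now take $K=q\lfloor1/(4q|\theta|)\rfloor$. Then $\|K\alpha\|\le1/(4q)$ and $qK\alpha=\pm\frac14+o(1)\bmod1$. Thus $\iota(x+K\alpha)=1-\iota(x)$ outside a set of measure $o(1)$. Let $u=\tilde f^{(K)}(x)$. For the flow under $\tilde f$, we get from (5)
$$T_u\tilde\tau z=\tilde\tau(x+K\alpha,s)\approx v^{1-\iota(x)}\tau(x+K\alpha,s)\approx v^{1-\iota(x)}\tau z\approx v\tilde\tau z.$$
If $\tilde\tau z=(x',s')$, the left side equals $(x'+K'\alpha,\ s'+\tilde f^{(K)}(x)-\tilde f^{(K')}(x'))$ for some $K'$. Hence $(z,\tilde\tau z)\in A_{\tilde f}(K,\gamma)$ with probability $1-O(\eta)-o(1)$. The same holds for $(z,v\tilde\tau z)$, because $\tilde f$ has period $1/2$. ∎

*Proof of Theorem 3.3.* Choose an open neighbourhood $U_0$ of $(f_0,\Lambda_{f_0})$ whose closure contains no product joining. Apply Lemma 3.4 inductively to $f_i$ and $U_i$, with $r=i+1$ and $\gamma_i=2^{-i-2}$, to get $f_{i+1}$ and $K_i$. Then choose an open neighbourhood $U_{i+1}$ of $(f_{i+1},\Lambda_{f_{i+1}})$ whose closure lies in $U_i$ and in the open set where $\Lambda(A_f(K_i,\gamma_i))>1-\gamma_i$.

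The functions $f_i$ converge to some $f$ of period $1/2$, with $f-f_0\in C^\infty$. Any limit point $\Lambda$ of $(\Lambda_{f_i})$ is a self-joining for $f$, different from $\mu\otimes\mu$. By the Borel–Cantelli lemma, $\Lambda$-almost every pair belongs to $A_f(K_i,\gamma_i)$ for all large $i$. So some ergodic component $\lambda\ne\mu\otimes\mu$ has the same property.

Suppose that $\lambda$ is carried by the graph of an automorphism $\Phi$. We may assume that $\Phi$ commutes with all $T_t$ on an invariant set of full measure. Put $u_i=f^{(K_i)}(x)$. By the definition of $A_f(K_i,\gamma_i)$, we have $T_{u_i}\Phi z\to v\Phi z$ almost everywhere. But $T_{u_i}\Phi z=\Phi(x+K_i\alpha,s)$ converges to $\Phi z$ in measure, since $\|K_i\alpha\|\to0$. As $v$ has no fixed point, this is a contradiction. ∎

We do not know the exact set of rotation numbers for which all von Neumann flows are simple.

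## 4. Factors and centralizer

For bounded partial quotients, the mild mixing assertion below is the main result of [5].

**Corollary 4.1.** *For every von Neumann flow, the group $\{T_t\}$ has index at most $R$ in the centralizer, and every factor map onto a nontrivial flow is at most $R$-to-one. Moreover the flow is mildly mixing, that is, it has no nontrivial rigid factor.*

*Proof.* The first assertion is Theorem 2.1 applied to graph joinings.

Let $\pi:X\to Y$ be a nontrivial factor map. By weak mixing, $Y$ is nonatomic and almost every point of $Y$ is aperiodic. Choose $z_0,\dots,z_R$ conditionally independently in a random fibre of $\pi$. The set $\{(z,z'):\pi z=\pi z'\}$ is $\mu\otimes\mu$-negligible, so Lemma 2.9 gives $z_j=T_pz_i$ for some $i\ne j$. Then $T_p$ fixes $\pi z_i$, and $p=0$. Hence the fibre measures are carried by at most $R$ points.

Finally, let $H$ be the closure of the flow in the Polish group $\operatorname{Aut}(Y)$. For $\Phi\in H$, lift the graph joining of $\Phi$ relatively independently to $X^2$. Almost every ergodic component of the lift projects onto that graph joining, and so differs from $\mu\otimes\mu$. By Theorem 2.1, the flow has finite index in $H$. By Baire's theorem it is open in $H$, hence closed, hence equal to $H$. So $t\mapsto T_t$ is a homeomorphism from $\mathbb R$ onto $H$, and $Y$ is not rigid. ∎

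**Remark 4.2.** Ryzhikov proved that a flow with twofold minimal self-joinings has minimal self-joinings of all orders (see [12]). This applies to the flows of Theorem 3.1.

## Appendix A. Twisting theorem

Here $f$ may be any right-continuous function of bounded variation with $\inf f>0$, provided the special flow is weakly mixing. Lemmas 2.3 and 2.4 remain valid in this setting.

**Theorem A.1.** *Let $\lambda\ne\mu\otimes\mu$ be an ergodic self-joining. For $\lambda$-almost every $(z,z')$, the base points $(x,x')$ form an untwisted pair.*

*Proof.* For each $\eta\in\{1/2,1/3,\dots\}$, choose a set $E_\eta\subset X^2$, compact in $(\mathbb T\times\mathbb R)^2$, with $\lambda(E_\eta)>1-\eta$. We require its elements to be generic for $\lambda$, and the orbits of their base points to avoid the discontinuities of $f$. Almost every pair visits each $E_\eta$ with asymptotic frequency $\lambda(E_\eta)$.

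Fix such a pair, and write $z_t=T_tz=(x_t,s_t)$ and $z'_t=T_tz'=(x'_t,s'_t)$. Let $k=k_n$, $\varepsilon$ and $M$ be as in Definition 2.2, and let $Q=q_{n+1}$. Since $J_n\ge1$, we have $\|k\alpha\|\to0$. Put
$$u(t)=t+f^{(k)}(x_t),\qquad w(t)=f^{(k)}(x_t)-f^{(k)}(x'_t).$$
In the quotient space,
$$z_{u(t)}=(x_t+k\alpha,\ s_t),\qquad z'_{u(t)}=(x'_t+k\alpha,\ s'_t+w(t)).\tag{6}$$
We call $t$ *twisting* if $\varepsilon/2\le|w(t)|\le M+\varepsilon$.

*Step 1. For fixed $\eta$ and large $n$, no twisting $t$ has both $(z_t,z'_t)$ and $(z_{u(t)},z'_{u(t)})$ in $E_\eta$.*

Otherwise we can extract a subsequence along which $(z_t,z'_t)\to(\zeta,\zeta')\in E_\eta$, $w(t)\to p\ne0$, and $(z_{u(t)},z'_{u(t)})$ converges in $E_\eta$. The points in (6) are brought to the fundamental domain by a bounded number of identifications, which we may assume constant. The function $f$ is continuous at each point of the orbits of the base points of $\zeta$ and $\zeta'$. So the last limit is $(\zeta,T_p\zeta')$. Both $(\zeta,\zeta')$ and $(\zeta,T_p\zeta')$ are then generic for $\lambda$, contrary to Lemma 2.4.

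*Step 2. The twisting times in $[0,L]$, where $L=Q\sup f$, have measure $o(Q)$.*

The map $u$ sends $[0,L]$ into $[0,2L]$. On the interval where $x_t=x+\ell\alpha$, it is a translation, with image contained in the interval of length $\sup f$ starting at $f^{(\ell+k)}(x)-s_0$. These starting points are at least $\inf f$ apart. Hence $u$ is at most $C$-to-one, where $C$ depends only on $f$. By Step 1, the twisting times in $[0,L]$ have measure at most $(1+2C)\eta L$ for large $n$. Since $\eta$ is arbitrary, the assertion follows.

*Step 3. Conclusion.*

For $1\le\ell<Q$, the times at which $x_t=x+\ell\alpha$ form a subinterval of $[0,L]$ of length at least $\inf f$. At such a time $x'_t=x'+(\ell+j)\alpha$, where
$$|f^{(\ell+j)}(x')-f^{(\ell)}(x)|\le2\sup f.$$
So $|j|\le C'J_n$, where $C'$ depends only on $f$. By (1),
$$|w(t)+D_k(\ell)|\le\sum_{|r|\le C'J_n}\big|f(x'+(\ell+r)\alpha+k\alpha)-f(x'+(\ell+r)\alpha)\big|.$$
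By Lemma 2.3(b), the mean of the right side over $0\le\ell<Q$ is at most
$$(2C'J_n+1)\,(2\|k\alpha\|+1/Q)\operatorname{Var}f,$$
which tends to $0$. The right side is therefore at most $\varepsilon/2$ for all but $o(Q)$ values of $\ell$. Each remaining $\ell\ge1$ with $\varepsilon\le|D_k(\ell)|\le M$ provides its own interval of twisting times, of length at least $\inf f$. By Step 2, there are only $o(Q)$ such integers. ∎
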